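\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\stopthm}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\pa}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\Om}{\Omega}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\im}{\operatorname{im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
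\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The Linear Jet Isomorphism Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

A geometric structure can be studied near a point through its Taylor series.
Once the freedom to change coordinates has been used up, there remains a space
of normal forms, acted on by the isotropy group of the flat model.  Local
invariants of the structure are invariants of this action, and local symmetries
fixing the point give elements of its stabilizers.  For Riemannian metrics the
group is $O(n)$, and it acts linearly on the Taylor coefficients in geodesic
normal coordinates.  This is why Riemannian invariants are governed by the
classical invariant theory of tensors.

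The conformal case looks quite different.  Let $h$ be a flat metric of any
signature on $\R^n$, $n\geq 3$.  Its conformal vector fields form a graded Lie
algebra $\g=\g_{-1}\oplus\g_0\oplus\g_1$, in which $\g_{-1}$ consists of the
translations, $\g_0$ of the rotations and dilations, and $\g_1$ is spanned by
\begin{equation}\label{K}
K_a=|x|^2\pa_a-2x_ax^b\pa_b .
\end{equation}
The isotropy group $P$ of the origin has Lie algebra $\p=\g_0\oplus\g_1$.  It
acts on the space $\cN_c$ of jets of metrics in conformal normal form, which was
introduced by Fefferman and Graham in \cite{FG}.  The flow of $K_a$ destroys the
normalization, and restoring it is a nonlinear operation, so the action is
nonlinear.  The flat metric is a fixed point.  The tangent space there is the
space $\wh W$ of formal infinitesimal deformations of the flat structure modulo
trivial ones, or equivalently of formal linearized Weyl tensors (Cotton tensors
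if $n=3$).  On $\wh W$ the group acts linearly, by M\"obius transformations.
Since $P$ is not reductive, the general theorems on formal linearization at a
fixed point (see \cite{GS}) say nothing about the relation between the two
actions.

The jet isomorphism theorem of \cite{FG} uses the ambient metric to identify
$\cN_c$ with a nonlinear variety of lists of tensors on $\R^{n+2}$.  Together
with the invariant theory of \cite{BEGr}, this determines the scalar conformal
invariants when $n$ is odd.  When $n$ is even, the ambient metric is obstructed
and ambiguous at a finite order, and the identification stops there.  Graham and
Hirachi \cite{GrH2}, \cite{Gr} continued it to all orders by enlarging $\cN_c$
to include the jets of an ambiguity tensor.  One is then left to decide which
invariants of the larger space do not depend on that tensor.

The purpose of this paper is to show that the nonlinearity can be removed
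altogether.  Our main result, Theorem~\ref{main}, is that \emph{in every
dimension $n\geq3$ and every signature, there is a $P$-equivariant polynomial
isomorphism $\cN_c\to\wh W$}.  It holds to all orders and involves no auxiliary
data.  Thus every question about the action of $P$ on jets of conformal
structures is equivalent to the same question about linearized Weyl tensors on
flat space.  We draw consequences of two kinds.

The first concerns invariants.  The conformally invariant natural tensors, of all
types and weights, correspond bijectively to the M\"obius invariant polynomials
in the jets of the linearized Weyl tensor, and the correspondence respects
products (Theorem~\ref{tensors}).  The proof also applies to differential
operators with any number of arguments.  Every M\"obius invariant operator of
positive degree in the linearized curvature is the leading term of a conformally
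invariant operator (Theorem~\ref{operators}).  This determines the conformally
invariant operators which vanish on conformally flat manifolds.  It is a little
surprising, since the corresponding statement in degree zero is false: Gover and
Hirachi \cite{GoH} proved that $\Delta^k$ has no curved analogue if $n$ is even
and $k>n/2$.

The second concerns symmetries.  We show that on a connected real-analytic
conformal manifold which is not conformally flat, every conformal map with a
fixed point, and every conformal vector field with a zero, is linear in suitable
analytic coordinates (Theorem~\ref{fixed}).  For vector fields this was proved in
definite signature by Frances \cite{Fr} and in Lorentz signature by Frances and
Melnick \cite{FM}.  In higher signature, results were known under assumptions on
the differential of the flow at the zero (\cite{FM}, \cite{CM}).  As far as we
know, the general case has been open.

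The proof of Theorem~\ref{main} does not use the ambient metric.  Cartan
connections on the flat model are parametrized by $\g$-valued $1$-forms, on which
$P$ acts linearly, and the nonlinearity comes from dividing by gauge
transformations.  Infinitesimally, this is the passage from the space $\Om^1$ of
polynomial $1$-forms to $F=\Om^1/d\Om^0$.  When $n$ is odd, $\Om^1\to F$ has an
equivariant right inverse and the theorem follows.  When $n$ is even it has none.
The central point of the paper is that $\Om^1\otimes\Om^1\to F\otimes F$
nevertheless does have one (Theorem~\ref{split}).  This suffices, because only
the terms of degree at least two have to be removed from the action.  We carry
out this reduction in Section~\ref{jets}.  In Section~\ref{forms} we invert the
coordinates, so that the $K_a$ become partial derivatives, and compute $\Om^1$
and $F$ as modules over the polynomial ring which they generate.  The right
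inverse is constructed in Section~\ref{splitting}.  Sections~\ref{invariants} and
\ref{maps} contain the applications.

We mention what is not proved here.  The isomorphism is not canonical, and we
give no closed formula for it.  We reduce the description of conformal invariants
to a problem in linear representation theory, but do not list the solutions of
that problem.  For smooth metrics, Theorem~\ref{fixed} gives only vanishing of
the curvature to infinite order at the fixed point, and not on an open set.

The program of studying local invariants through the action of a parabolic group
on normal forms is due to Fefferman \cite{F}.  Other approaches to conformal
invariants are the tractor calculus of \cite{Go} and, for invariants of a metric
and a density, the work of Alexakis \cite{A}.  The invariant tensors with
nonzero linear part were classified in \cite{GrH1}.  The idea of controlling jets
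of conformal structures by a linear deformation complex appears in \cite{Gr}.
The failure of $\Om^1\to F$ to split reflects the fact, familiar from \cite{BG},
that the critical power of the Laplacian factors through $d$ by an operator which
is not invariant on all $1$-forms.  Our use of commutative algebra in the $K_a$
is related to the Fourier transform method of \cite{KOSS}.

Everything below is local, $n\geq 3$, and the signature is arbitrary.  The
dilations grade the polynomial tensor fields on $\R^n$; we call the degree the
\emph{weight}, so that $x^a$ and $dx^a$ have weight $1$ and $K_a$ raises weight
by $1$.  For a graded space $V$, we write $\wh V$ for the product of its graded
pieces and $V^*$ for the direct sum of their duals.  The group $P$ acts on
$\wh V$ rather than on $V$, and a weight-preserving map is called
$P$-equivariant if its extension to the completions is.

\section{Jets and Cartan Connections}\label{jets}

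Let $G$ be the conformal group of the compactification of $(\R^n,h)$.  The
stabilizer of the origin is $P=G_0\ltimes\exp\g_1$, where $G_0=CO(h)$.  A jet of
a metric $g$ at the origin is in \emph{conformal normal form} if $g(0)=h$, the
coordinates are geodesic normal coordinates, and the symmetrization of
$\nabla^j\operatorname{Ric}$ vanishes at the origin for every $j\geq0$.  The
space $\cN_c$ of such infinite jets, its truncations $\cN_c^N$ at order $N$, and
the action of $P$ on them are defined in Chapter~8 of \cite{FG}.

We use the following intrinsic description.  A conformal structure on $M$ has a
normal Cartan connection $\omega$ on a principal $P$-bundle $\cG\to M$ (see
\cite{CS}).  A point $u\in\cG$ amounts to the $1$-jet of a choice of scale
together with an orthonormal frame, and these are just the choices needed to put
the structure in normal form.  So $\cN_c$ is the set of isomorphism classes of
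jets of conformal structures with a marked point $u\in\cG$, and $p\in P$ acts by
replacing $u$ with $up^{-1}$.

The equations of $\cN_c$ express certain linear combinations of the Taylor
coefficients of each order as polynomials in those of lower order.  Hence $\cN_c$
is a graph over its tangent space at $h$, given by polynomial maps which commute
with dilations (\cite{FG}, Chapter~8).  This tangent space is $\wh W$, where
$$
W=\frac{\{\text{symmetric $2$-tensors on $\R^n$ with polynomial coefficients}\}}
{\{\mathcal L_\xi h+\Upsilon h:\ \xi,\ \Upsilon\text{ polynomial}\}} .
$$
Here $W$ is graded by the degree of the coefficients, and $P$ acts on $\wh W$ as
on variations of the flat conformal structure.  Let $W^N$ be the quotient of $W$
by the elements of weight greater than $N$.

\begin{theorem}\label{main}
There is a $P$-equivariant bijection $\Lambda:\cN_c\to\wh W$ which takes $h$ to
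$0$ and whose differential at $h$ is the identity.  For every $N$ it induces a
polynomial bijection $\cN_c^N\to W^N$ with polynomial inverse.
\end{theorem}

Let $\Om^j$ denote the space of polynomial $j$-forms on $\R^n$, and let
$Z\subset\Om^0$ consist of the polynomials vanishing at the origin.  Put
$F=\Om^1/dZ$, so that
\begin{equation}\label{seq}
0\longrightarrow Z\overset{d}{\longrightarrow}\Om^1\longrightarrow F
\longrightarrow0
\end{equation}
is exact.  Through the identification $Z\cong\Om^0/\R$, this is a sequence of
$\g$-modules.  We will deduce Theorem~\ref{main} from the following result, to be
proved in Sections~\ref{forms} and \ref{splitting}.

\begin{theorem}\label{split}
For $k\geq2$, the projection $(\Om^1)^{\otimes k}\to F^{\otimes k}$ has a
$P$-equivariant right inverse.  For $k=1$ it has one if and only if $n$ is odd.
\end{theorem}

It is convenient to allow all Cartan connections of type $(G,P)$, normal or not,
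and to carry sections of associated bundles along.  If $U$ is a
finite-dimensional $P$-module, let $J(U)$ be the space of polynomial sections
over $\R^n$ of the homogeneous bundle $G\times_PU$.  It is a $\g$-module, and we
identify it with the polynomial maps $\g_{-1}\to U$ by means of $x\mapsto e^x$.
Fix $r\geq0$ and irreducible $P$-modules $\E_1,\dots,\E_r$, and set
$$
\mathsf J=J(\E_1)\otimes\cdots\otimes J(\E_r).
$$
Only the case $r=0$ is needed for Theorem~\ref{main}.

Let $(\cG,\omega)$ be a Cartan geometry and $u\in\cG$.  For small $x\in\g_{-1}$,
let $\sigma_u(x)$ be the image of $u$ under the time one flow of
$\omega^{-1}(x)$.  The projection of $\sigma_u$ to $M$ is a chart, the
\emph{exponential chart} of $u$, and $\sigma_u$ is a section over it.  We have
$$
\sigma_u^*\omega=dx+\Ad(e^{-x})\alpha,\qquad \alpha(x^a\pa_a)=0,
$$
for a $\g$-valued $1$-form $\alpha$.  Let $\cC\subset\wh\Om^1\otimes\g$ be the
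space of formal $1$-forms with $\alpha(x^a\pa_a)=0$.  Its elements vanish at the
origin, so it contains only positive weights.  If
$\phi=(\phi_1,\dots,\phi_r)$ are sections of the bundles associated to the
$\E_i$, regarded as equivariant functions on $\cG$, we call the Taylor series of
$(\alpha,\phi\circ\sigma_u)$ the \emph{radial form} of $(\omega,\phi)$ at $u$.
It determines the jet of $(\omega,\phi)$ along the fiber of $u$ up to
isomorphism.  So $P$ acts on radial forms by $u\mapsto up^{-1}$.

Conversely, any $\g$-valued $1$-form $\alpha$ with $\alpha(0)$ small defines a
Cartan connection
$$
\omega_\alpha=\omega_{MC}+\Ad(g^{-1})\alpha
$$
on $G\to G/P$ near the fiber over the origin.  Here $\omega_{MC}$ is the
Maurer--Cartan form and $g$ is the point of $G$.  Let $\nu(\alpha,\phi)$ be the
radial form of $(\omega_\alpha,\phi)$ at $1\in G$.  It is computed by solving
ordinary differential equations in power series.  Each of its Taylor coefficients
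is therefore a rational function of finitely many Taylor coefficients of
$(\alpha,\phi)$, regular at $\alpha=0$ and polynomial on $\{\alpha(0)=0\}$.  The
map $\nu$ has three properties.
\begin{enumerate}
\item If $\alpha\in\cC$, then $\nu(\alpha,\phi)=(\alpha,\phi)$.  Indeed
$\sigma_1(x)=e^x$ in this case.
\item $\nu(p\alpha,p\phi)=p\,\nu(\alpha,\phi)$ for $p\in P$, where $P$ acts on
the left hand side by its \emph{linear} action on forms and sections.  Indeed,
left translation by $p$ carries $(\omega_\alpha,\phi,p^{-1})$ to
$(\omega_{p\alpha},p\phi,1)$.
\item The differential at $\alpha=0$ of the $\cC$-component of $\nu$ annihilates
$df$ for every $\g$-valued function $f$ with $f(0)=0$.  Indeed, the vector field
$g\mapsto f(gP)g$ generates automorphisms of the bundle $G\to G/P$ fixing $1$,
and the Lie derivative of $\omega_{MC}$ along it is $\Ad(g^{-1})df$.
\end{enumerate}
Since $\wh\Om^1\otimes\g=\cC\oplus(d\wh Z\otimes\g)$, these properties identify
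the tangent space of $\cC$ at $0$ with the $P$-module $\wh F\otimes\g$.  They
also show that $P$ acts on radial forms by polynomial maps.

Let $\cA$ be the space of polynomials in the Taylor coefficients of a radial form
$(\alpha,\phi)$ which are linear in each $\phi_i$.  Let $\cA^k$ consist of those
vanishing to order $k$ at $\alpha=0$.  These are $P$-modules, and
$$
\gr^k\cA=\cA^k/\cA^{k+1}=\big(\textstyle\bigodot^k(F\otimes\g)\otimes
\mathsf J\big)^* .
$$

\begin{proposition}\label{graded}
There is an isomorphism of $P$-modules
$R:\cA^1\to\bigoplus_{k\geq1}\gr^k\cA$ which preserves the filtrations and
induces the identity on each $\gr^k\cA$.  If $n$ is odd, the same holds with
$\cA$ in place of $\cA^1$ and the sum taken over $k\geq0$.
\end{proposition}

\noindent
{\it Proof using Theorem~\ref{split}.}
Tensoring with $\g^{\otimes k}$ and symmetrizing, we obtain for $k\geq2$ an
equivariant right inverse
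$$
s_k:\textstyle\bigodot^k(F\otimes\g)\to\bigodot^k(\Om^1\otimes\g)
$$
of the projection.  For $I\in\cA$, let $(I\circ\nu)_k$ be the term of degree $k$
in the Taylor expansion of $I\circ\nu$ at $\alpha=0$.  It is a linear functional
on $\bigodot^k(\Om^1\otimes\g)\otimes\mathsf J$, and by (2) it depends
equivariantly on $I$.  Put
$$
R_k(I)=(I\circ\nu)_k\circ(s_k\otimes1)\in\gr^k\cA,\qquad k\geq2 .
$$
Suppose $I\in\cA^k$.  Then $(I\circ\nu)_j=0$ for $j<k$, and by (1) and (3),
$(I\circ\nu)_k$ is the pullback of the class of $I$ in $\gr^k\cA$.  So $R_k(I)$
is this class.  Let $R_1:\cA^1\to\gr^1\cA$ be the projection, and set
$R=\sum_{k\geq1}R_k$.  The weights in $F\otimes\g$ are positive and those in
$\mathsf J$ are bounded below, so a given weight occurs in only finitely many
$\gr^k\cA$.  Hence the sum is finite on each element, and on each weight space
$R$ is triangular with the identity on the diagonal.  If $n$ is odd, $s_1$ exists
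too, and we define $R_k$ on $\cA$ by the displayed formula for all $k\geq0$.
\stopthm

Taking the radial form of the normal Cartan connection defines an equivariant
polynomial map $\iota:\cN_c\to\cC$.  In the other direction, every Cartan
connection has an underlying conformal structure.  Taking the first variation of
the structure underlying $\omega_\alpha$ defines an equivariant linear map
$\Om^1\otimes\g\to W$.  It annihilates exact forms, which give Lie derivatives as
in (3), so it descends to a map $\pi:F\otimes\g\to W$.  The structure underlying
the normal connection is the original one.  Therefore
\begin{equation}\label{retract}
\pi\circ d\iota=\text{identity on }W,
\end{equation}
where $d\iota$ is the differential at $h$.

\medskip
\noindent
{\it Proof of Theorem~\ref{main} using Proposition~\ref{graded}.}
Take $r=0$.  The restriction of $R^{-1}$ to $\gr^1\cA=(F\otimes\g)^*$ is the
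transpose of an equivariant polynomial map $\Lambda_\cC:\cC\to\wh F\otimes\g$
which vanishes at $0$ and whose differential there is the identity.  Set
$\Lambda=\pi\circ\Lambda_\cC\circ\iota$.  This is equivariant, and its
differential at $h$ is the identity by \eqref{retract}.  Write $\cN_c$ as a graph
over $\wh W$.  Since $\Lambda$ commutes with dilations and all weights are
positive, the component of weight $j$ of $\Lambda(w)$ is $w_j$ plus a polynomial
in the $w_i$ with $i<j$.  Such a map and all its truncations have polynomial
inverses.
\stopthm

\section{Polynomial Forms}\label{forms}

In this section and the next we complexify, and take $h$ to be the standard form
on $\C^n$.  Let
$$
S=\C[K_1,\dots,K_n],\qquad \m=(K_1,\dots,K_n),\qquad Q=\textstyle\sum_aK_a^2 .
$$
By a \emph{module} we mean a $\p$-module which is graded by integer weights,
bounded below, with finite-dimensional graded pieces.  This is the same thing as
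a graded $\so(n)$-equivariant $S$-module with those finiteness properties.  Maps
of modules are $\p$-linear.  The symbol $\otimes$ denotes the tensor product over
$\C$, with the diagonal action.  The \emph{socle} of a module is the subspace
annihilated by $\m$.

If $U$ is a finite-dimensional module, then $J(U)$ lies in the parabolic category
$\cO$ of finitely generated $\g$-modules on which $\g_0$ acts semisimply and
$\g_{-1}$ locally nilpotently; see \cite{H}, Chapter~9.  Every object $X$ of
$\cO$ is finitely generated over $S$.  The elements of $X$ killed by a power of
$\m$ form its largest finite-dimensional $\g$-submodule, which we denote by
$X_0$.  The modules in \eqref{seq} have the infinitesimal character of the
trivial representation and contain no vectors of weight $0$.  So they have no
finite-dimensional $\g$-submodules, and hence no socle.

\begin{lemma}\label{primes}
Let $B$ be a finitely generated module with no socle.  Then its associated primes
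are among $(0)$ and $(Q)$.  In particular, every nonzero element of $\g_1$ acts
injectively on $B$.
\end{lemma}
\begin{proof}
The associated primes are homogeneous and invariant under the connected group
$\operatorname{Spin}(n,\C)$.  The only such primes are $(0)$, $(Q)$ and $\m$, and
$\m$ is associated only if there is a socle.
\end{proof}

We say that an irreducible $\g_0$-module is of \emph{form type} if it occurs in
some $\bigwedge^j\g_1$.  It then has weight $j$, and as an $\so(n)$-module it is
$\bigwedge^j\C^n$, or one of its two halves if $j=n/2$.  The theorems of Kostant
\cite{K} and Casselman--Osborne \cite{CO} imply that \emph{if a $\g$-module $X$
in $\cO$ has the infinitesimal character of the trivial representation, then
every constituent of $H_i(\g_1,X)=\Tor_i^S(\C,X)$ is of form type}.  This applies
to $Z$, $\Om^1$ and $F$.  In particular these are generated over $S$ by their
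subspaces of form type.

\begin{lemma}\label{gamma}
Let $0\to A\to A'\to A''\to0$ be an exact sequence of modules, where $A''$ is a
direct summand of $F$.  Let $A_1\subset A$ be the submodule generated by the
subspaces of form type of weight at least $3$.  Then the sequence is the pushout
of an extension of $A''$ by $A_1$.
\end{lemma}
\begin{proof}
Choose a minimal equivariant presentation
$$
0\to\cR\to S\otimes H_0(\g_1,A'')\to A''\to0 .
$$
Lift the last map to $A'$.  The lift restricts to a map $\gamma:\cR\to A$, and
the given sequence is the pushout of the presentation along $\gamma$.  Now $\cR$
is generated by a copy of $H_1(\g_1,A'')$.  This consists of form types, and its
weights are at least $3$ since those of $F$ are at least $2$.  So
$\gamma(\cR)\subset A_1$.
\end{proof}

The polynomials decompose as $\bigoplus|x|^{2i}\mathcal H_l$, where
$\mathcal H_l$ is the space of harmonic polynomials of degree $l$.  If
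$\mathcal H_l$ is a constituent of $\bigwedge^j\C^n$, then either $l=0$ and
$j\in\{0,n\}$, or $l=1$ and $j\in\{1,n-1\}$.  When $n$ is odd, parity shows that
the only subspace of form type in $Z$ is the one spanned by the $x_a$.  By
Lemma~\ref{gamma}, \eqref{seq} splits in this case.

For the rest of this section, $n=2m\geq4$.  The subspaces of form type in $Z$
are then spanned by
\begin{equation}\label{Ztypes}
x_a,\qquad |x|^{n-2}x_a,\qquad |x|^n .
\end{equation}
Introduce the inverted coordinates $y=x/|x|^2$.  By \eqref{K}, $K_a=\pa/\pa y^a$.
So $Q$ is the Laplacian in $y$, and $S$ acts on a $1$-form by differentiating its
components with respect to the $dy_a$.  Put
$$
\ell=\log|y|,\qquad \Gamma=|y|^{2-n}=|x|^{n-2} .
$$
We have
$$
Q\ell=(n-2)|y|^{-2},\qquad Q|y|^{-2j}=2j(2j+2-n)|y|^{-2j-2},
$$
and $H(K)f(|y|^2)=2^lH(y)f^{(l)}(|y|^2)$ for $H\in\mathcal H_l$.  Consequently
$\Gamma$ is a nonzero multiple of $Q^{m-1}\ell$, and the annihilators in $S$ of
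\begin{equation}\label{ann}
\ell,\quad |y|^{-2},\quad \Gamma,\quad |y|^{-n}\qquad\text{are}\qquad
(Q^m),\quad (Q^{m-1}),\quad (Q),\quad (0).
\end{equation}
Since $K_a\ell=x_a$, the module $L=\m\ell$ is contained in $Z$, and it contains
$\Gamma$.  Set
\begin{align*}
\theta_{ab}&=x_a\,dx_b-x_b\,dx_a
=-\tfrac12\big(K_a|y|^{-2}\,dy_b-K_b|y|^{-2}\,dy_a\big),\\
\eta_{ab}&=K_a\Gamma\,dy_b-K_b\Gamma\,dy_a=(2-n)|x|^{n-4}\theta_{ab},
\end{align*}
and let $T=dL+\sum S\theta_{ab}\subset\Om^1$.  Then $\eta_{ab}$ is a nonzero
multiple of $Q^{m-2}\theta_{ab}$, and
\begin{equation}\label{Tfacts}
Q^{m-1}\theta_{ab}=0,\qquad Q^{m-1}T=\m\,d\Gamma,\qquad Q^mT=0,\qquad
K_a\,d\Gamma=\textstyle\sum_bK_b\eta_{ab}.
\end{equation}

\begin{lemma}\label{structure}
Up to shifts of weight, \eqref{seq} is the direct sum of the two sequences
\begin{gather}
0\to S\xrightarrow{\ (K_a)\ }S^n\to F_1\to0,\label{free}\\
0\to L\overset{d}{\longrightarrow}T\to F_2\to0 .\label{torsion}
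\end{gather}
Moreover $Q^{m-1}F_2=0$, and \eqref{torsion} is the pushout of an extension of
$F_2$ by $Q^{m-1}L=\m\Gamma$.
\end{lemma}
\begin{proof}
The first two expressions in \eqref{Ztypes} lie in $L$, the second being a
multiple of $K_a\Gamma$.  The third is $|y|^{-n}$.  So $Z=L+S|y|^{-n}$.  By
\eqref{ann}, the first summand is torsion and the second is free, so the sum is
direct.

The highest weights of $\mathcal H_l\otimes\C^n$ are $(l+1)$ and, for $l\geq1$,
also $(l-1)$ and $(l,1)$, together with $(l,-1)$ if $n=4$.  Hence the subspaces
of form type in $\Om^1$ are spanned by
$$
dx_a,\qquad\theta_{ab},\qquad\eta_{ab},\qquad d(|x|^{n-2}x_a),\qquad
|y|^{-n}dy_a,\qquad d|x|^n .
$$
Here $|y|^{-n}dy_a=|x|^{n-2}dx_a-2|x|^{n-4}x_a\,x^bdx_b$ is polynomial because
$n\geq4$.  The first four expressions lie in $T$, and
$d|x|^n=\sum_aK_a(|y|^{-n}dy_a)$.  As before we conclude that
$\Om^1=T\oplus\bigoplus_aS\,|y|^{-n}dy_a$, with the second summand free.  This
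gives the decomposition.

The module $F_2$ is generated by the $\theta_{ab}$, so it is killed by $Q^{m-1}$.
Since $|x|^n\notin L$, the only subspace of form type of weight at least $3$ in
$L$ is spanned by the $K_a\Gamma$.  The last statement now follows from
Lemma~\ref{gamma}.
\end{proof}

Observe that \eqref{free} does not split, so neither does \eqref{seq}.  This
proves the negative part of Theorem~\ref{split}.  The rest of this section
shows that a weak form of splitting is recovered after tensoring with a suitable
module.

\begin{definition}
A module $B$ is \emph{regular} if $Q$ acts injectively on $B$ and $B/QB$ has no
socle.
\end{definition}

\noindent
A regular module has no socle.  The module $S^n$ is regular.  So is $F_1$: it is
torsion-free since the $K_a$ have no common factor, and by \eqref{free} it has
depth $n-1\geq3$.

\begin{lemma}\label{product}
If $B_1$ and $B_2$ are finitely generated modules with no socle, then
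$B=B_1\otimes B_2$ is regular.
\end{lemma}
\begin{proof}
Choose a basis of $\g_1$ in which $Q=2K_+K_-+K_3^2+\cdots+K_n^2$.  Let
$H\in\so(n)$ satisfy $[H,K_\pm]=\pm K_\pm$ and commute with $K_3,\dots,K_n$.
Decompose $B$ into eigenspaces of $H\otimes1$, and call the component of a vector
or an operator with the largest eigenvalue its top part.  The top parts of the
operators $K_+$, $K_-$, $Q$ on $B$ are
$$
K_+\otimes1,\qquad 1\otimes K_-,\qquad 2K_+\otimes K_- .
$$
These are injective by Lemma~\ref{primes}.  So $K_\pm$ and $Q$ are injective on
$B$.

We claim that $K_+b_-=K_-b_+$ implies $b_+\in K_+B$.  We may assume that $b_\pm$
are nonzero and have a fixed weight.  Comparing top parts shows that
$1\otimes K_-$ takes the top part of $b_+$ into $K_+B_1\otimes B_2$.  Since
$1\otimes K_-$ is injective on $(B_1/K_+B_1)\otimes B_2$, the top part of $b_+$
is $(K_+\otimes1)c$ for some eigenvector $c$.  Replacing $b_\pm$ by
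$b_\pm-K_\pm c$ preserves the equation and lowers the top eigenvalue of $b_+$.
Only finitely many eigenvalues occur in each weight, so the claim follows.

Now suppose that $\m b\subset QB$, and write $K_\pm b=Qb_\pm$.  Then
$K_+b_-=K_-b_+$, so $b_+=K_+c$ for some $c$.  Hence $K_+(b-Qc)=0$, and $b=Qc$.
\end{proof}

\begin{proposition}\label{inject}
Suppose that $B$ is regular, or that $B=F$, or that $B=\Om^1$.  Then every map
from $Z\otimes B$ to an irreducible module extends to $\Om^1\otimes B$.
\end{proposition}
\begin{proof}
The ideal $\m$ acts by zero on an irreducible module, and $\g_0$ acts
semisimply.  So we must show that $H_0(\g_1,Z\otimes B)\to
H_0(\g_1,\Om^1\otimes B)$ is injective.  After multiplying the part of $B$ of
weight $j$ by $(-1)^j$, this is the map
$$
d\otimes1:Z\otimes_SB\to\Om^1\otimes_SB .
$$
We treat the two summands in Lemma~\ref{structure} separately.  For \eqref{free}
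the map is $b\mapsto(K_ab)$, which is injective since $B$ has no socle.  For
\eqref{torsion}, the kernel of $L\otimes_SB\to T\otimes_SB$ is the image of the
connecting homomorphism, and by Lemma~\ref{structure} this factors as
\begin{equation}\label{connect}
\Tor_1^S(F_2,B)\to\m\Gamma\otimes_SB\to S\Gamma\otimes_SB\to L\otimes_SB .
\end{equation}
In particular, the kernel lies in $Q^{m-1}(L\otimes_SB)$.  Since $F=F_1\oplus F_2$
and $\Om^1=S^n\oplus T$, there are three cases to consider.

First let $B$ be regular.  The modules $Q^iF_2/Q^{i+1}F_2$ define equivariant
coherent sheaves on the cone $\{Q=0\}$.  The complement of the origin in the cone
is a single orbit, so these sheaves are locally free on it.  Also
$\Tor_1^S(S/(Q),B)=0$, since $Q$ is injective on $B$.  Hence $\Tor_1^S(F_2,B)$ is
supported at the origin, and each of its elements is killed by a power of $\m$.
But $S\Gamma\otimes_SB\cong B/QB$ has no socle.  So the composition
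\eqref{connect} vanishes.

Next let $B=F_2$.  Then $Q^{m-1}(L\otimes_SB)=0$, and there is nothing to prove.

Finally let $B=T$, and let $\xi$ be in the kernel.  By \eqref{Tfacts},
$\xi=s\ell\otimes d\Gamma$ for some $s\in\m$.  Interior multiplication by the
vector field $K_a$ is an $S$-linear map $\Om^1\to Z$, since the $K_a$ commute.
It takes the torsion submodule $T$ into the torsion submodule $L$, and its
composition with $d$ is multiplication by $K_a$.  Therefore $K_a\xi=0$.  By
\eqref{ann} and \eqref{Tfacts}, the rule $s'\ell\otimes\beta\mapsto s'\beta$
defines an $S$-linear map $L\otimes_ST\to T$.  Applying it gives
$K_as\,d\Gamma=0$, that is, $K_aK_bs\Gamma=0$ for all $a$, $b$.  Since the
annihilator of $\Gamma$ is the prime ideal $(Q)$, we have $s=Qs'$ for some
$s'\in S$.  The last identity in \eqref{Tfacts} now gives
$$
\xi=s'\sum_aK_a\ell\otimes K_a\,d\Gamma
=s'\sum_{a,b}K_aK_b\ell\otimes\eta_{ab}=0,
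$$
because $\eta_{ab}$ is skew.
\end{proof}

\section{Equivariant Splitting}\label{splitting}

We continue to assume that $n$ is even, and we fix $B=F$ or $B=\Om^1$.  Call a
finite-dimensional module $U$ \emph{admissible} if every map $Z\otimes B\to U$
extends to $\Om^1\otimes B$.  Proposition~\ref{inject} says that irreducible
modules are admissible.  Our goal is to show that every $U$ is.  This is not a
formal consequence, for it is easy to give extensions of modules which have the
corresponding property for irreducible targets and do not split.  We will
integrate by parts to trade $U$ for an additional tensor factor, to which
Lemma~\ref{product} can be applied.

We need three standard facts.  The first is Frobenius reciprocity: if $A$ is a
$\g$-module whose restriction to $\p$ is a module in our sense, then evaluation
at the origin gives
\begin{equation}\label{frob}
\Hom_\g(A,J(U))=\Hom_\p(A,U).
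\end{equation}
So $U$ is admissible if and only if every $\g$-map $Z\otimes B\to J(U)$ extends
to a $\g$-map on $\Om^1\otimes B$.  If $V$ is a finite-dimensional $\g$-module,
then $J(U\otimes V)\cong J(U)\otimes V$.

The second is that generalized Verma modules with dominant integral highest
weight are projective (\cite{H}, \S\S3.8, 9.8).  In dual form: if $\V$ is an
irreducible finite-dimensional $\g$-module, then $J(\V/\g_1\V)$ is the injective
hull of $\V$ in $\cO$, and $\V/\g_1\V$ is irreducible.  In particular $\Om^0$ is
injective, and so is $\Om^0\otimes V$ for every finite-dimensional $\g$-module
$V$.

The third is integration by parts.  Put $U'=U^*\otimes\bigwedge^n\g_1$, so that
there is an invariant pointwise pairing
$\langle\cdot,\cdot\rangle:J(U)\otimes J(U')\to\Om^n$.  By \eqref{frob}, a
$\g$-map $\Phi:A\otimes J(U')\to\Om^n$ is, for each fixed $a\in A$, a
differential operator in $\psi\in J(U')$ with polynomial coefficients.  So there
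is a unique $\Phi^\flat(a)\in J(U)$ such that
\begin{equation}\label{parts}
\Phi(a\otimes\psi)=\langle\Phi^\flat(a),\psi\rangle+d(D_a\psi)
\end{equation}
for some differential operator $D_a$.  The uniqueness shows that
$\Phi^\flat:A\to J(U)$ is a $\g$-map.  Similarly, a $\g$-map
$e:J(U_1')\to J(U_2')$ is a differential operator, and its formal adjoint
$e^t:J(U_2)\to J(U_1)$ is a $\g$-map.

\begin{lemma}\label{tractor}
If $V$ is a finite-dimensional $\g$-module, then
$U=\bigwedge^n\g_1\otimes V^*$ is admissible.
\end{lemma}
\begin{proof}
In this case $X=J(U')=\Om^0\otimes V$ is injective in $\cO$.  So it contains the
injective hull of $X_0$ as a direct summand:
$$
X=X_1\oplus\textstyle\bigoplus_iJ(\E_i')
$$
as $\g$-modules, where the $\E_i$ are irreducible and $X_1$ has no socle.  Let
$e:X\to X$ be the projection onto $X_1$.  Given a $\g$-map
$f:Z\otimes B\to J(U)$, write $f=(1-e)^tf+e^tf$.

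The map $(1-e)^t$ factors through $\bigoplus_iJ(\E_i)$.  Since the $\E_i$ are
admissible, the first term extends.  For the second, consider the $\g$-map
$$
Z\otimes B\otimes X_1\to\Om^n,\qquad
z\otimes b\otimes\psi\mapsto\langle f(z\otimes b),\psi\rangle .
$$
The module $B\otimes X_1$ is regular by Lemma~\ref{product}.  By
Proposition~\ref{inject} and \eqref{frob}, the map extends to a $\g$-map
$\Psi:\Om^1\otimes B\otimes X_1\to\Om^n$.  Set $\Phi=\Psi\circ(1\otimes1\otimes
e)$.  Then $\Phi^\flat:\Om^1\otimes B\to J(U)$ extends $e^tf$, by the uniqueness
in \eqref{parts}.
\end{proof}

\begin{proposition}\label{all}
Every finite-dimensional module $U$ is admissible.
\end{proposition}
\begin{proof}
Let $X=J(U')$.  The module $J(X_0)=\Om^0\otimes X_0$ is injective in $\cO$, so
the inclusion $X_0\to J(X_0)$ extends to $X$.  Evaluating at the origin gives a
$\p$-linear retraction $X\to X_0$.  Thus $X=X_0\oplus X_1$ as $\p$-modules, where
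$X_1\cong X/X_0$ is finitely generated and has no socle.

Given a $\g$-map $f:Z\otimes B\to J(U)$, consider the $\p$-map
$$
Z\otimes B\otimes X\to\textstyle\bigwedge^n\g_1,\qquad
z\otimes b\otimes\psi\mapsto\langle f(z\otimes b),\psi\rangle(0).
$$
Its restriction to $Z\otimes B\otimes X_0$ extends to $\Om^1\otimes B\otimes X_0$
by Lemma~\ref{tractor}.  Its restriction to $Z\otimes B\otimes X_1$ extends to
$\Om^1\otimes B\otimes X_1$ by Lemma~\ref{product} and
Proposition~\ref{inject}.  By \eqref{frob}, we obtain a $\g$-map
$\Phi:\Om^1\otimes B\otimes X\to\Om^n$ such that
$\Phi(dz\otimes b\otimes\psi)=\langle f(z\otimes b),\psi\rangle$.  Then
$\Phi^\flat$ extends $f$.
\end{proof}

\noindent
{\it Proof of Theorem~\ref{split}.}
We saw in Section~\ref{forms} that the complexification of \eqref{seq} splits if
$n$ is odd and does not split if $n$ is even.  In the odd case, tensor powers of
a right inverse give right inverses for all $k$.

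Let $n$ be even.  For each $j$, let $U_j$ be the quotient of $Z\otimes B$ by the
elements of weight greater than $j$.  By Proposition~\ref{all}, the extensions of
the projection $Z\otimes B\to U_j$ to $\Om^1\otimes B$ form a nonempty affine
space, which is finite-dimensional.  An inverse system of such spaces satisfies
the Mittag-Leffler condition, so its limit is nonempty.  An element of the limit
is a retraction $\Om^1\otimes B\to Z\otimes B$.  Hence
$\Om^1\otimes B\to F\otimes B$ has a right inverse, for $B=F$ and for $B=\Om^1$.
If $k\geq2$, the map $(\Om^1)^{\otimes k}\to F^{\otimes k}$ is a composition of
$k$ maps, each of which changes one factor.  After permuting the factors, each is
the tensor product of one of these two maps with an identity.  So the composition
has a right inverse.

In both cases the right inverse is complex and $\p$-linear.  Its real part is a
right inverse equivariant under the identity component of $P$.  Averaging over
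the finite group of components makes it $P$-equivariant.
\stopthm

This completes the proofs of Proposition~\ref{graded} and Theorem~\ref{main}.

\section{Invariant Tensors and Operators}\label{invariants}

Let $\F$ be an irreducible representation of $P$; the associated bundle is a
weighted tensor bundle.  A \emph{conformally invariant natural tensor} of type
$\F$ is a section of this bundle, given by a universal polynomial in a metric,
its inverse, and the covariant derivatives of its curvature, which does not
depend on the choice of metric in the conformal class.  Evaluation at the origin
identifies such tensors with the $P$-equivariant polynomial maps $\cN_c\to\F$.
This is shown for scalars in Chapter~9 of \cite{FG}, and the proof does not
depend on $\F$.  Invariants involving the volume form are included by twisting
$\F$ with the orientation character.  Theorem~\ref{main} therefore gives the
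following.

\begin{theorem}\label{tensors}
For every $n\geq3$ and every $\F$, the map $I\mapsto I\circ\Lambda$ is an
isomorphism from
$$
\textstyle\bigoplus_{k\geq0}\Hom_P\big(\bigodot^kW,\F\big)
$$
onto the space of conformally invariant natural tensors of type $\F$.  These
isomorphisms commute with tensor products and contractions.  In particular, the
algebra of scalar conformal invariants is isomorphic to the algebra of scalar
M\"obius invariants of the linearized Weyl tensor (the linearized Cotton tensor
if $n=3$).
\end{theorem}

\noindent
Thus not only does every M\"obius invariant have a curved extension, but the
extensions can be chosen so that all algebraic relations among the M\"obius
invariants continue to hold exactly.  There is no restriction on the weight when
$n$ is even.

In the same way, a \emph{conformally invariant natural operator} from
$\E_1,\dots,\E_r$ to $\F$ is a $P$-equivariant polynomial $D(g,\phi)$ with values
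in $\F$, linear in each $\phi_i$.  Here $g\in\cN_c$, and $\phi_i$ is the jet of a
section in the exponential chart.  If $D\neq0$, let $k$ be its order of vanishing
at $g=h$.  The term of degree $k$ in its Taylor expansion there is an element of
\begin{equation}\label{leading}
\Hom_P\big(\textstyle\bigodot^kW\otimes\mathsf J,\F\big),
\end{equation}
which we call the \emph{leading term} of $D$.  The elements of \eqref{leading}
are the M\"obius invariant differential operators on $\R^n$ whose coefficients
are homogeneous of degree $k$ in the jets of the linearized curvature.  We have
$k\geq1$ if and only if $D$ vanishes on conformally flat manifolds.

\begin{theorem}\label{operators}
Let $k\geq1$, or let $n$ be odd and $k\geq0$.  Then every nonzero element of
\eqref{leading} is the leading term of a conformally invariant natural operator.
Consequently, in every dimension, the space of conformally invariant natural
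operators which vanish on conformally flat manifolds is isomorphic to the direct
sum of the spaces \eqref{leading} over $k\geq1$.
\end{theorem}
\begin{proof}
Let $f$ belong to \eqref{leading}.  Composing with $\pi$ in each of the first $k$
arguments gives a $P$-invariant element of $\gr^k\cA\otimes\F$.  Its image under
$R^{-1}$ is a $P$-invariant element $I$ of $\cA^k\otimes\F$.  Then
$D(g,\phi)=I(\iota(g),\phi)$ is a conformally invariant natural operator, and its
leading term is $f$ by \eqref{retract}.  For the second statement, note that only
finitely many of the spaces \eqref{leading} are nonzero, by homogeneity.  So
every operator vanishing on conformally flat manifolds is reduced to zero by
finitely many subtractions of operators of the kind just constructed.
\end{proof}

The same proof applies to spinor bundles, with $P$ replaced by its double cover.
The one case not covered by Theorem~\ref{operators} is that of $n$ even and
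$k=0$, which is the problem of curved analogues of flat operators.  For $r=1$,
Eastwood and Slov\'ak \cite{ES} constructed curved analogues of all flat
operators except the longest one in each Bernstein--Gelfand--Gelfand pattern, and
\cite{GoH} shows that there are real exceptions.  A single factor of curvature
removes every such obstruction.  For instance, let $n$ be even and $j>n/2$.
Although $\Delta^j$ has no curved analogue, the product of the linearized Weyl
tensor with $\Delta^j$ belongs to \eqref{leading} with $k=1$.  So there is a
conformally invariant natural operator on densities of weight $j-n/2$ with
leading term $W_{abcd}\,\Delta^j$.

\section{Conformal Maps with a Fixed Point}\label{maps}

By Theorem~\ref{main}, the stabilizers in $P$ of jets of conformal structures are
exactly the stabilizers of elements of $\wh W$.  The latter can be studied by
commutative algebra.  We use this to prove the following.

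\begin{theorem}\label{fixed}
Let $(M,[g])$ be a smooth conformal manifold of dimension $n\geq3$ and arbitrary
signature.  Let $x\in M$, and suppose that the Weyl tensor (the Cotton tensor if
$n=3$) does not vanish to infinite order at $x$.  Then every local conformal
diffeomorphism fixing $x$, and every local conformal vector field vanishing at
$x$, is linear in some exponential chart centered at $x$.

In particular, if $(M,[g])$ is connected and real-analytic, then either it is
locally conformally flat, or every local conformal map or vector field is
analytically linearizable at each of its fixed points or zeros.
\end{theorem}

\noindent
The chart is allowed to depend on the map.  Some hypothesis on the curvature is
necessary, as the flat examples $K_a$ show.

We identify $\g_1$ and its dual with $\C^n$, and write $K_b=b^aK_a$.  Then $S$ is
the ring of polynomial functions on $\C^n$.

\begin{lemma}\label{nilpotent}
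Let $B$ be a finitely generated module with no socle.  Let $A\in\so(n)$ be
nilpotent, and let $b\notin\im A$.  Then $A+K_b$ acts injectively on $\wh B$.
\end{lemma}
\begin{proof}
Put $t=K_b$.  Suppose that $w=\sum_{j\geq d}w_j$ is annihilated by $A+t$, where
$w_j$ has weight $j$ and $w_d\neq0$.  Then
\begin{equation}\label{recur}
Aw_d=0,\qquad Aw_{j+1}=-tw_j .
\end{equation}
By Lemma~\ref{primes}, $t$ is injective on $B$.  Since $\im A=(\ker A)^\perp$,
the linear function $t$ does not vanish identically on $\ker A$.

Suppose first that $t(\lambda)\neq0$ for some null vector $\lambda\in\ker A$.
Let $I\subset S$ be the ideal of the line $\C\lambda$, and put
$B'=B[t^{-1}]\supset B$.  The associated primes of $B$ are contained in $I$, by
Lemma~\ref{primes} and because $\lambda$ is null.  So Krull's intersection
theorem gives $\bigcap_kI^kB'=0$.  Let $k$ be the largest integer such that all
the $w_j$ lie in $I^kB'$.  The quotient
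$$
C=I^kB'/I^{k+1}B'
$$
is a finitely generated graded module over $S[t^{-1}]/(I)=\C[t,t^{-1}]$.  The
derivation $A$ maps $S$ into $I$, since $A\lambda=0$.  So $A$ acts on $C$ and
commutes there with $t$.  It is locally nilpotent on $I^kB$, whose image
generates $C$.  Therefore $A^N=0$ on $C$ for some $N$.  By \eqref{recur}, the
images of the $w_j$ in $C$ satisfy $t^Nw_j=\pm A^Nw_{j+N}=0$.  So they all
vanish, contrary to the choice of $k$.

Suppose next that $t$ vanishes on all null vectors in $\ker A$.  Then these do
not span $\ker A$.  So the restriction of the quadratic form to $\ker A$ has rank
one, and $t$ vanishes on its radical.  It follows that $b$ is congruent modulo
$\im A$ to a non-null vector in $\ker A$.  Conjugating by an element of
$\exp\g_1$ changes $b$ by an arbitrary element of $\im A$, so we may assume that
$b$ itself is non-null and $Ab=0$.  Then $A\in\so(b^\perp)$.  If $A=0$,
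\eqref{recur} contradicts the injectivity of $t$.  Otherwise, complete $A$ to an
$\mathfrak{sl}_2$-triple in $\so(b^\perp)$, with semisimple element $H$.  The
triple commutes with $t$.  By \eqref{recur},
$$
t^jw_d=\pm A^jw_{d+j}
$$
is a nonzero vector lying in both the kernel of $A$ and the image of $A^j$, in a
finite-dimensional $\mathfrak{sl}_2$-module.  So it involves only eigenvalues of
$H$ which are at least $j$.  But it involves the same eigenvalues as $w_d$.  This
is a contradiction for large $j$.
\end{proof}

\noindent
{\it Proof of Theorem~\ref{fixed}.}
Choose $u\in\cG$ over $x$, and let $w\in\wh W$ be the image under $\Lambda$ of
the jet of the structure at $u$.  By hypothesis this jet is not flat, so
$w\neq0$.  A conformal map $\varphi$ fixing $x$ lifts to an automorphism of the
Cartan geometry, and $\varphi(u)=up$ for some $p\in P$.  Then $p$ fixes the jet,
so $pw=w$.  If $p\in G_0$, then
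$$
\varphi(\sigma_u(v))=\sigma_{up}(v)=\sigma_u(\Ad(p)v)\,p,\qquad v\in\g_{-1},
$$
so $\varphi$ is linear in the exponential chart of $u$.  Changing $u$ conjugates
$p$.  Thus we must show that $p$ is conjugate in $P$ to an element of $G_0$.  Let
$\varepsilon\in\g_0$ be the generator of the dilations.  Its orbit under $P$ is
the affine space $\mathbb A=\varepsilon+\g_1$, and its stabilizer is $G_0$.  So
we must show that $p$ has a fixed point in $\mathbb A$.

The stabilizer of $w$ is an algebraic subgroup of $P$, since $\wh W$ is the
inverse limit of the algebraic representations $W^N$.  Hence it contains both
factors of the Jordan decomposition $p=p_s\exp X$, and $Xw=0$.  Write $X=A+K_b$
with $A\in\g_0$.  Since $X$ is nilpotent, $A$ is a nilpotent element of $\so(h)$.
By \eqref{retract}, $W$ is isomorphic to a submodule of $F\otimes\g$.  This is an
iterated extension of shifted copies of $F$, so $W$ is finitely generated and has
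no socle.  Lemma~\ref{nilpotent} now shows that $b\in\im A$, which means that $X$
has a zero in $\mathbb A$.  The zeros of $X$ form an affine subspace preserved by
$p_s$.  Since $p_s$ acts semisimply on the linear span of this subspace, it has a
fixed point in the subspace.  This point is fixed by $p$.

A conformal vector field vanishing at $x$ determines in the same way an element
of $\p$ annihilating $w$.  The argument applies with the additive Jordan
decomposition, and shows that the flow is linear in some exponential chart.

Finally, if the structure is real-analytic, so are its exponential charts.  If in
addition $M$ is connected and the Weyl (or Cotton) tensor vanishes to infinite
order at one point, then it vanishes identically, and $M$ is locally conformally
flat.
\stopthm

\end{document}
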